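# QUANTUM UNIQUE ERGODICITY FOR THE LAPLACIAN WITH FREQUENT RANDOM INTERCHANGE OF BOUNDARY CONDITIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Laplacian in an analytic, strictly convex planar domain whose boundary is divided at random into Dirichlet and Neumann arcs on a small scale $\varepsilon$. We prove that, with probability $1-O(\varepsilon^\infty)$, every eigenfunction with frequency in a fixed range of order $\varepsilon^{-1}$ is asymptotically equidistributed in position and direction. The same holds for all sufficiently accurate quasimodes and for time averages of all waves in this range. The disorder may have any fixed strength, and nothing is assumed about the billiard flow. The theorem applies to the disc, where it fails for periodic interchange.

## Introduction

This paper deals with short-wave eigenfunctions of a planar boundary value problem with frequent interchange of boundary conditions. In such problems the boundary is cut into many arcs of length of order $\varepsilon$, which carry the Dirichlet and Neumann conditions in turn. One wants to describe the eigenelements as $\varepsilon\to0$, and in particular to learn what changes when the arcs are not arranged periodically.

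The homogenized problems were identified in [1]–[3], among other works. Gadyl'shin [4] constructed asymptotic expansions for periodic interchange. Borisov [5] obtained two-sided estimates and the leading terms of the asymptotics for arcs of unequal lengths. Norm resolvent estimates for nonperiodic interchange were proved in [6]. These results concern waves much longer than the arcs. In that range periodic and nonperiodic interchange lead to limits of the same type.

For short waves the basic question is how the eigenfunctions are distributed in phase space. Under a classical boundary condition, most of them equidistribute if the billiard flow is ergodic [7], [8]. Equidistribution of *all* eigenfunctions is called quantum unique ergodicity [9]. It is known in arithmetic situations [10], but can fail even for ergodic billiards [11]. Smooth strictly convex billiards are never ergodic, and they carry quasimodes concentrated near the boundary [12]. Chatterjee and Galkowski [13] obtained quantum unique ergodicity in Euclidean domains by adding to the Laplacian a nonlocal operator built from its eigenfunctions. There are also results for random matrices and finite-volume lattice models, see [14], [15].

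Physicists expect a wall that is irregular on the scale of the wavelength to make the eigenfunctions ergodic, even in a disc [16], [17]. In [17] diffuse reflection is postulated, and in [18] reflection laws for rough surfaces are derived formally. We know of no earlier proof of this expectation.

In the present paper we prove it, for all eigenfunctions, for random interchange of boundary conditions. Thus at frequencies of order $\varepsilon^{-1}$ nonperiodicity determines the leading term of the asymptotics.

The difficulty is that an exceptional eigenfunction can be correlated with the boundary in an arbitrary way, so its reflections cannot simply be averaged. We show that such an eigenfunction would produce a random quasimode whose orthogonal expansion involves only polylogarithmically many arcs at a time. This quasimode splits into two parts. In one, the wave arriving at the wall is independent of the nearby arcs. In the other, the departing wave is. Each part is stationary for a random billiard with a unique stationary measure.

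Several ingredients have known sources. The coercivity in Lemma 2.1 is of the kind used for planar screens [19]. Rellich identities are used near glancing rays as in [7], [20]. The comparison of matrix powers under resampling follows [21]. The splitting was suggested by the Lax–Phillips subspaces [22] and by the use of Toeplitz relations in norm estimates for random matrices, as in the appendix to [23]. For stationary measures of random billiards see [24].

## 1. Formulation of the problem and the main results

Let $\Omega\subset\mathbb R^2$ be a bounded convex domain whose boundary is real analytic, has positive curvature, and has length one. Let $x(s)$, $s\in\mathbb T=\mathbb R/\mathbb Z$, be the counterclockwise natural parametrization of $\partial\Omega$, and let $\nu$ be the outward normal. We put $\varepsilon=1/N$, where $N$ is a large integer.

Let $\omega=(\omega_j)_{j\in\mathbb Z}$ be independent and identically distributed. They determine a closed set $\gamma(\omega)\subset\mathbb R$ in one of two ways.

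**(C1)** $\omega_j=(a_j,b_j)\in[0,1/2]^2$, where $a_j+b_j\ge c_0>0$ and the law of $\omega_j$ is not a point mass, and $\gamma=\bigcup_j[j-a_j,j+b_j]$. In this case we put $k_*=\pi$.

**(C2)** $\omega_j$ describes the part in $[j,j+1)$ of a Poisson process of constant positive intensity. The set $\mathbb R\setminus\gamma$ is the union of the intervals $(t-1/4,t+1/4)$ over those points $t$ of the process that have no other point within distance one. In this case we put $k_*=\infty$.

We continue the variables $\omega_j$, $-N/2<j\le N/2$, with period $N$, and set $\gamma_\varepsilon=\{x(s):s/\varepsilon\in\gamma(\omega)\}$. Under (C1) this is a set of the type considered in [5], with arcs of comparable lengths. We study the problem
$$
-\Delta\psi=\lambda\psi\ \text{ in }\Omega,\qquad \psi=0\ \text{ on }\gamma_\varepsilon,\qquad \partial_\nu\psi=0\ \text{ on }\partial\Omega\setminus\gamma_\varepsilon. \tag{1.1}
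$$
By $H$ we denote the self-adjoint operator $-\varepsilon^2\Delta$ with these boundary conditions, defined by its quadratic form.

For real $a\in C_c^\infty(\Omega\times\mathbb R^2)$, let $A=a^{w}(x,-i\varepsilon\nabla)$ be its Weyl quantization, compressed to $L_2(\Omega)$. The Liouville mean of $a$ is
$$
\langle a\rangle_k=\frac1{2\pi|\Omega|}\int_\Omega\int_{S^1}a(x,ke)\,de\,dx .
$$
In the three theorems below, (C1) or (C2) holds, and we fix $a$, a compact set $K\subset(0,k_*)$, and numbers $\delta,M>0$.

**Theorem 1.1.** *For all large $N$, with probability at least $1-\varepsilon^M$, every normalized eigenfunction of (1.1) with $k=\varepsilon\sqrt\lambda\in K$ satisfies*
$$
|(A\psi,\psi)-\langle a\rangle_k|\le\delta. \tag{1.2}
$$

By the Borel–Cantelli lemma, almost surely every sequence of such eigenfunctions equidistributes in phase space. In particular, almost surely
$$
\sup_{\psi:\ \varepsilon\sqrt\lambda\in K}\Big|\int_O|\psi|^2dx-\frac{|O|}{|\Omega|}\Big|\to0
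$$
for every open $O\subset\Omega$ with $|\partial O|=0$. There are no whispering gallery modes, bouncing ball modes or strong scars.

Theorem 1.1 is a particular case of a statement about quasimodes.

**Theorem 1.2.** *There is $\rho>0$ such that for all large $N$, with probability at least $1-\varepsilon^M$, inequality (1.2) holds for all $k\in K$ and all $\psi\in D(H)$ with $\|\psi\|=1$ and $\|(H-k^2)\psi\|\le\rho\varepsilon$.*

In the next theorem the initial state may be chosen with full knowledge of $\omega$.

**Theorem 1.3.** *There is $t_0$ such that for all large $N$, with probability at least $1-\varepsilon^M$,*
$$
\Big|\frac1{t_1}\int_0^{t_1}(Ae^{-itH/\varepsilon}u,e^{-itH/\varepsilon}u)\,dt-(\langle a\rangle_{\sqrt H}\,u,u)\Big|\le\delta\|u\|^2
$$
*for all $t_1\ge t_0$ and all $u$ in the spectral subspace of $\sqrt H$ corresponding to $K$.*

**Remark 1.1.** Nonperiodicity is essential. Let $\Omega$ be a disc and let all $(a_j,b_j)$ coincide. There is a basis of eigenfunctions, each containing only angular harmonics from one residue class modulo $N$. For $k<\pi$ the angular momentum on the energy shell has modulus at most $k/2\pi<1/2$. Hence every semiclassical measure of these eigenfunctions lies on a single level set of the angular momentum. By Theorem 1.1, an arbitrarily small fixed amount of disorder destroys all these limits.

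**Remark 1.2.** As is usual in this subject, the boundary condition changes with $\varepsilon$. We obtain no rate in (1.2). The restriction $k<\pi$ in (C1) excludes Bragg reflection from the underlying lattice. Under (C2) there is no lattice and no such restriction.

The paper is organized as follows. Section 2 treats the boundary layer, and Section 3 gives deterministic estimates in $\Omega$. In Section 4 we prove equidistribution for a class of random quasimodes. Theorems 1.1–1.3 are deduced in Section 5. The Appendix shows that the wall scatters in almost every direction.

Throughout, constants are uniform in $k\in K$, $N$ and $\omega$. We use the standard semiclassical calculus and the basic properties of semiclassical measures [25, Chapters 4, 5].

## 2. The boundary layer

We use the stretched variable $t=s/\varepsilon$. Functions of $\xi$ also denote the corresponding functions of $-i\partial_t=-i\varepsilon\partial_s$. Put
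$$
\vartheta(\xi)=(k^2-\xi^2)_+^{1/2},\qquad \Lambda(\xi)=(\xi^2-k^2)_+^{1/2}-i\vartheta(\xi).
$$
Let $\mathcal G$ be the class of locally finite unions $\gamma$ of closed intervals such that every interval of length $3$ contains a subinterval of $\gamma$ of length $c_0$. Under (C2) we take $c_0=1/2$. Let $H^r_\pm=\{v:\langle t\rangle^{\pm3/4}v\in H^r(\mathbb R)\}$, where $\langle t\rangle=(1+t^2)^{1/2}$.

The trace of a wave reflected by a flat wall solves the problem
$$
v=0\ \text{ on }\gamma,\qquad \Lambda v=g\ \text{ on }\mathbb R\setminus\gamma, \tag{2.1}
$$
where $g$ describes the incident wave.

**Lemma 2.1.** *For $\gamma\in\mathcal G$, problem (2.1) is uniquely solvable from $H^{-1/2}$ to $H^{1/2}$ and from $H^{-1/2}_\pm$ to $H^{1/2}_\pm$. The solution operator $G_\gamma$ is bounded uniformly in $\gamma$.*

**Proof.** We have
$$
\sqrt2\,\operatorname{Re}e^{i\pi/4}(\Lambda v,v)=(|\xi^2-k^2|^{1/2}v,v).
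$$
The Logvinenko–Sereda theorem [26] states that $\|w\|\le C\|w\|_{L_2(\gamma)}$, uniformly in $\gamma\in\mathcal G$, if $\widehat w$ is supported in $[-2k,2k]$. Hence $\|v\|\le C\|\mathbf 1_{|\xi|>2k}v\|$ when $v$ vanishes on $\gamma$. The form is therefore uniformly coercive on such functions in $H^{1/2}$, and the Lax–Milgram lemma applies.

For the weighted spaces it suffices to show that $\|w\Lambda w^{-1}-\Lambda\|_{L_2\to L_2}\to0$ as $\delta\to0$, where $w=\langle\delta t\rangle^{3/4}$. The opposite weight follows by transposition.

Split $\Lambda$ into a smooth symbol of order one and a compactly supported symbol. The first contributes $O(\delta)$ by the pseudodifferential calculus. The second has kernel $O(|t-t'|^{-3/2})$, while
$$
|w(t)/w(t')-1|\le(\delta|t-t'|)^{3/4}\langle\delta t'\rangle^{-3/4}.
$$
By scaling, its contribution is at most $C\delta^{1/2}$ times the norm of the operator with kernel $|t-t'|^{-3/4}\langle t'\rangle^{-3/4}$. This kernel passes the Schur test on $|t-t'|\le1$ and is square integrable elsewhere. ∎

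Let $e_\xi=e^{i\xi t}$ and $U_{\gamma,\xi}=G_\gamma e_\xi\in H_-^{1/2}$. We write $\gamma_n\to\gamma$ if, on every compact set avoiding some fixed discrete set, $\gamma_n$ coincides with $\gamma$ for large $n$.

**Lemma 2.2.** *(1) If $\gamma_n\to\gamma$ in $\mathcal G$, $k_n\to k$ and $\xi_n\to\xi$, then $U_{\gamma_n,\xi_n}\to U_{\gamma,\xi}$ weakly in $H^{1/2}_-$.*

*(2) If $\gamma,\gamma'\in\mathcal G$ coincide outside $(-3,3)$, then $W=U_{\gamma',\xi}-U_{\gamma,\xi}$ is uniformly bounded in $H^{1/2}_+\subset L_1$.*

**Proof.** In (1) the sequence is bounded. Every weak limit solves the limiting problem, since points have zero $H^{1/2}$-capacity. Uniqueness identifies the limit.

For (2), take $\chi\in C_c^\infty$ equal to one near $[-3,3]$. Then $(1-\chi)W=0$ on $\gamma$ and $(1-\chi)\Lambda W=0$ off $\gamma$. Thus
$$
W=\chi W+G_\gamma(\chi\Lambda W-\Lambda\chi W), \tag{2.2}
$$
and the argument of $G_\gamma$ is bounded in $H_+^{-1/2}$. ∎

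Functions on $\mathbb T$ are $N$-periodic functions of $t$. For our $N$-periodic set $\gamma(\omega)$, the operator $G_\gamma$ acts on them, and we denote it by $G$. Averaging the weighted estimate over all translates of the weight shows that $G$ is uniformly bounded in $L_2(\mathbb T)$. The weak form of (2.1) gives
$$
G^*g=\overline{G\overline g},\qquad G-G^*=2iG^*\vartheta G. \tag{2.3}
$$
Consequently the operator $T=1+2i\vartheta G$ has inverse $T^{-1}v=\overline{T\overline v}$.

On $\mathbb T$ we use the left semiclassical quantization $\operatorname{Op}$. Let $\mathbf 1_j$ be the indicator of $[\varepsilon j,\varepsilon(j+1))$, with indices taken modulo $N$.

A uniformly bounded family $D=D_N(\omega)$ is called *local* if, for some $R$, the block $\mathbf 1_iD\mathbf 1_j$ vanishes for $|i-j|>R$ and depends only on the $\omega_l$ with $|l-i|\le R$. It is called *quasilocal* if it can be approximated arbitrarily well in norm by local families, uniformly in $\omega$ and large $N$.

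Quasilocal families form a $*$-algebra. It contains $\operatorname{Op}(b)$ for $b\in C_c^\infty$, and all continuous compactly supported functions of $\xi$. Its elements commute up to $o(1)$ with continuous functions of $s$.

**Lemma 2.3.** *The family $G$ is quasilocal.*

**Proof.** If $\gamma=\gamma'$ near $\operatorname{supp}\phi$, then (2.1) gives
$$
\phi G_\gamma-G_{\gamma'}\phi=G_{\gamma'}[\Lambda,\phi]G_\gamma. \tag{2.4}
$$
Also $\|[\Lambda,e_\eta]\|\le C(|\eta|^{1/2}+|\eta|)$. Hence $\|e_\eta Ge_{-\eta}-G\|\le C|\eta|^{1/2}$ for $\eta\in2\pi\varepsilon\mathbb Z$.

Take $\chi\in C_c^\infty(-1,1)$ equal to one near zero. Summing over $\eta$ against the Fourier coefficients of $\chi(t/R)$, we see that multiplying the kernel of $G$ by $\chi((t-t')/R)$ changes $G$ by $O(R^{-1/2})$.

In each remaining block $(i,j)$, replace $\gamma$ by the periodic set that agrees with it within distance $R^3$ of $i$ and contains all other points. By (2.4) with $\phi=\chi((t-i)/R^3)$, the block changes by $O(R^{-3/2})$. There are $O(R)$ diagonals, so the total change is $O(R^{-1/2})$. ∎

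For the infinite random set, write $U=U_{\gamma(\omega),\xi}$ and
$$
\Delta_j=\mathbb E(U\mid\omega_l,\,l\le j)-\mathbb E(U\mid\omega_l,\,l<j).
$$
Changing $\omega_0$ changes $\gamma$ only in $(-3,3)$, so $\Delta_0$ is bounded in $H_+^{1/2}$ by Lemma 2.2. Define
$$
\ell(\xi)=\mathbb E\int_0^1U\overline{e_\xi}\,dt,\qquad r=1+2i\vartheta\ell,\qquad \sigma(\xi,\xi')=\frac1{2\pi}\mathbb E|\widehat{\Delta_0}(\xi')|^2 .
$$
The reflection law of the wall is the following kernel on $(-k,k)$:
$$
Q(\xi,d\xi')=|r(\xi)|^2\delta_\xi(d\xi')+4\vartheta(\xi)\vartheta(\xi')\sigma(\xi,\xi')\,d\xi'.
$$

**Lemma 2.4.** *Let $k_N\to k$ and $m\in C_c(-k_*,k_*)$. The compressions of $\mathbb EG$ and $\mathbb E(G^*mG)$ to the frequencies $|\xi|<k_*$ are Fourier multipliers. Their symbols converge locally uniformly to the continuous functions*
$$
\ell(\xi)\qquad\text{and}\qquad m(\xi)|\ell(\xi)|^2+\int m(\xi')\sigma(\xi,\xi')\,d\xi'. \tag{2.5}
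$$
*The kernel $Q$ is a Markov kernel and preserves Lebesgue measure.*

**Proof.** The averaged operators commute with integer translations in $t$, and under (C2) with all translations. This proves the first assertion.

We may assume $m$ smooth. The symbols equal $\mathbb E\int_0^1U\overline{e_\xi}\,dt$ and $\mathbb E\int_0^1(mU)\overline U\,dt$, computed for the periodized set. By Lemma 2.2(1), along every sequence $\xi_N\to\xi$ they converge to the same expressions for the infinite set, and those are continuous in $\xi$.

The only frequency of $\mathbb EU$ in $(-k_*,k_*)$ is $\xi$, so $\mathbb EU$ contributes $m|\ell|^2$. The series $U-\mathbb EU=\sum\Delta_j$ is orthogonal, and $\Delta_j(t)$ has the law of $e^{i\xi j}\Delta_0(t-j)$. Its contribution is therefore $\mathbb E\int_{\mathbb R}(m\Delta_0)\overline{\Delta_0}\,dt$. This proves (2.5).

By (2.3), the operator $V=1+2i\vartheta^{1/2}G\vartheta^{1/2}$ is unitary on the span of the harmonics with $|\xi|<k_N$. By (2.5), the symbol of $\mathbb E(V^*mV)$ tends to $Qm$. Taking $m=1$ near $[-k,k]$ gives $Q1=1$. The identity $\operatorname{tr}V^*mV=\operatorname{tr}m$ gives $\int_{-k}^kQm\,d\xi=\int_{-k}^km\,d\xi$. ∎

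The next lemma is proved in the Appendix.

**Lemma 2.5.** *For every $k\in(0,k_*)$ and every $\xi\in[-k,k]$, we have $\sigma(\xi,\xi')>0$ for almost all $\xi'\in(-k,k)$.*

## 3. Estimates for the Cauchy data

Regard $x(s)$ as a complex-valued function. Its holomorphic continuation $x(s+iy)$ gives coordinates in a collar $0\le y<2y_0$ of the boundary. Put $\mathsf c=|x'(s+iy)|^2$. Then $\mathsf c(s,0)=1$, and positivity of the curvature gives $\partial_y\mathsf c\le-c<0$ if $y_0$ is small.

Let $u\in H^1(\Omega)$ and $f=(\varepsilon^2\Delta+k^2)u\in L_2(\Omega)$. In the collar,
$$
(\varepsilon^2\partial_y^2+k^2\mathsf c-\xi^2)u=\mathsf cf. \tag{3.1}
$$
We introduce
$$
u_0=u|_{\partial\Omega},\qquad u_1=\varepsilon\partial_\nu u,\qquad g=\Lambda u_0-u_1,\qquad \widetilde g=g+2i\vartheta u_0,
$$
and $\mathcal N(u)=\|u\|+\varepsilon^{-1}\|f\|$. The functions $g$ and $\widetilde g$ describe the waves arriving at and leaving the wall. If $u\in D(H)$, then $u_0$ solves (2.1), so we have the exact relations
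$$
u_0=Gg,\qquad \widetilde g=Tg. \tag{3.2}
$$
The norm in $H^1_\varepsilon$ is $\|u\|+\|\varepsilon\nabla u\|$.

**Lemma 3.1.** *For $0<\delta\le1$ and every $u$ as above, with no boundary condition imposed,*
$$
\|\mathbf 1_{|\xi|>k+\delta}\,g\|\le C\varepsilon^{1/2}\delta^{-3/4}\mathcal N(u),\qquad
\|g\|^2\le C\delta\|u_0\|^2+C_\delta\mathcal N(u)^2. \tag{3.3}
$$
*If $u\in D(H)$, then*
$$
\|g\|+\|u_0\|\le C\mathcal N(u), \tag{3.4}
$$
$$
\|\mathbf 1_{|\xi|>k+\delta}\,u\|_{H^1_\varepsilon(y<y_0)}+\|u\|_{H^1_\varepsilon(y<4\varepsilon)}\le C_\delta\,\varepsilon^{1/2}\mathcal N(u). \tag{3.5}
$$

**Proof.** Let $\zeta(y)$ be a cut-off function supported in the collar and equal to one for $y\le y_0$. By (3.1) and the interior gradient estimate,
$$
F_0:=(\varepsilon^2\partial_y^2-\Lambda^2)(\zeta u)=\zeta\mathsf cf+yw,\qquad\|w\|\le C\mathcal N(u).
$$
For each harmonic with $|\xi|>k$, integration by parts gives $g=-\varepsilon^{-1}\int_0^\infty e^{-\Lambda y/\varepsilon}F_0\,dy$. Since $\Lambda\ge c\sqrt\delta$ for $|\xi|>k+\delta$, the Cauchy–Schwarz inequality yields the first bound in (3.3).

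Let $v=\chi(\xi)u$ with $\chi\in C_c^\infty$, $0\le\chi\le1$. Then $v$ satisfies (3.1) with right side $F=\chi\mathsf cf+k^2[\mathsf c,\chi]u$, and $\|[\mathsf c,\chi]\|\le C_\chi\varepsilon y$. The equation and interpolation give $\|\varepsilon v_y\|\le C_\chi\mathcal N(u)$. With norms in $L_2(\mathbb T)$, put
$$
E(y)=\|\varepsilon v_y\|^2+((k^2\mathsf c-\xi^2)v,v),\qquad\text{so that}\qquad E'=k^2(\mathsf c_yv,v)+2\operatorname{Re}(F,v_y). \tag{3.6}
$$
Thus $|E(0)|\le C\int(|E|+|E'|)\,dy\le C_\chi\mathcal N(u)^2$. If $\chi=1$ for $|\xi|\le k+\delta$ and $\chi=0$ for $|\xi|\ge k+2\delta$, then
$$
\|\chi g\|^2\le2\|\chi u_1\|^2+2\|\Lambda\chi u_0\|^2\le2E(0)+C\delta\|u_0\|^2.
$$
This completes (3.3). For $u\in D(H)$ we have $\|u_0\|\le C\|g\|$ by (3.2), and a small $\delta$ gives (3.4).

Now let $v=\zeta(1-\chi)u$ with the same $\chi$. It satisfies (3.1) with a right side of norm $O(\varepsilon\mathcal N(u))$. Multiply by $\overline v$, integrate, and use $\mathsf c\le1$:
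$$
c_\delta\|v\|_{H^1_\varepsilon}^2\le\varepsilon|((1-\chi)u_1,(1-\chi)u_0)|+C_\delta\varepsilon\mathcal N(u)^2.
$$
Since $\operatorname{Re}(\Lambda u_0,u_0)=\operatorname{Re}(g,u_0)$, the boundary product is at most $2\|g\|\|u_0\|$. As $\delta$ is arbitrary, this bounds the first term in (3.5).

For the harmonics with $|\xi|\le k+1$, solve the ordinary differential equation $(\varepsilon^2\partial_y^2-\Lambda^2)u=F_0$ on $0<y<4\varepsilon$. Its Cauchy data are bounded by (3.4), and $\|F_0\|_{L_2(y<4\varepsilon)}\le C\varepsilon\mathcal N(u)$. This bounds the second term. ∎

Let $\mathcal M=\mathbb T\times(-k,k)$. A chord with direction $e$ has tangential momentum $\xi=ke\cdot x'(s)$ at each of its ends. The billiard map $\beta:\mathcal M\to\mathcal M$ sends the data at the beginning of a chord to the data at its end. It preserves $ds\,d\xi$.

We write $\xi=k\cos\varphi$ and give the closure $\overline{\mathcal M}$ the coordinates $(s,\varphi)\in\mathbb T\times[0,\pi]$, in which $\beta$ does not depend on $k$. Put $J=(\vartheta\circ\beta)/\vartheta$, and let $s_n$ be the first component of $\beta^n$.

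**Lemma 3.2.** *(1) The map $\beta$ extends to an analytic diffeomorphism of $\overline{\mathcal M}$ that fixes the boundary pointwise. The function $J$ is analytic and positive, and $J=1+O(\vartheta)$.*

*(2) For each $n\ne0$ there are $C,c>0$ such that, for all $s,s'$ and $\delta>0$, the set $\{\xi:\operatorname{dist}(s_n(s,\xi),s')<\delta\}$ is covered by at most $C$ intervals of length $C\delta^c$.*

**Proof.** The initial angle of the chord from $x(s)$ to $x(s')$ is
$$
\varphi=\arg\frac{x(s')-x(s)}{x'(s)\sin\pi(s'-s)}.
$$
It is analytic on the closed strip $0\le s'-s\le1$, and $\partial_{s'}\varphi>0$ there. The final angle is treated in the same way. Both angles of a short chord equal half the curvature times its length, up to a quadratic error. This proves (1).

As $\varphi$ runs over $[0,\pi]$, the point $s_n$ winds $|n|$ times around $\mathbb T$. So $s_n(s,\cdot)$ is a nonconstant analytic function for every $s$. By compactness, $\overline{\mathcal M}$ is covered by finitely many rectangles, on each of which some derivative $\partial_\varphi^ms_n$, $m\ge1$, is bounded away from zero. Rolle's theorem and the van der Corput sublevel estimate give (2). ∎

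Let $\Sigma$ be the class of bounded families of functions $F(s,\xi)$ that are supported in $\vartheta\ge(\ln N)^{-C}$ for some $C$ and satisfy
$$
|\partial^\alpha F|\le C_\alpha\varepsilon^{-|\alpha|/10}(\ln N)^{C_\alpha}.
$$
This class is invariant under composition with $\beta$ and lies in the symbol class $S_{1/8}$. On it, $\operatorname{Op}$ respects products and adjoints up to $o(1)$, and $\|\operatorname{Op}(F)\|\le\sup|F|+o(1)$.

**Lemma 3.3.** *For $F\in\Sigma$ and every $u$ as above,*
$$
\Big|\|\operatorname{Op}(F)g\|-\|\operatorname{Op}(J^{1/2}F\circ\beta)\widetilde g\|\Big|\le C\varepsilon^{-1}\|f\|+o(1)(\|g\|+\|u_0\|).
$$
*The estimate depends on $F$ only through the constants in the definition of $\Sigma$.*

**Proof.** For an amplitude $b(s,e)$ define $I_b:L_2(\mathbb T)\to L_2(S^1)$ by
$$
(I_bv)(e)=(2\pi\varepsilon)^{-1/2}\int e^{-ike\cdot x(s)/\varepsilon}b(s,e)v(s)\,ds.
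$$
An amplitude of size $O(\varepsilon^{3/4})$ gives an operator of norm $O(\varepsilon^{1/4})$. Green's formula and the trace inequality $\int_{S^1}|\widehat f(ke/\varepsilon)|^2de\le C\varepsilon\|f\|^2$ give
$$
\|I_1u_1+I_{ike\cdot\nu}u_0\|\le C\varepsilon^{-1}\|f\|. \tag{3.7}
$$
Here and below, the harmonics of $u_1$ with $|\xi|>2k$ are negligible by nonstationary phase. The rest of $u_1$ has norm at most $C(\|g\|+\|u_0\|)$.

Identify $T^*S^1$ with the set of oriented lines, the line through $x$ with direction $e$ corresponding to $(e,-k\,x\cdot e^\perp)$. To a line that meets $\Omega$, assign the value of $\vartheta^{1/2}F$ at its exit point, and to other lines assign zero. The derivatives of the exit point are bounded by powers of $1/\vartheta$, so this is a symbol in $S_{1/8}$.

Apply its quantization to the function in (3.7). Up to $O(\varepsilon^{3/4})$, this multiplies the amplitudes by $b_++b_-$. Here $b_\pm$ is supported in $\pm e\cdot\nu>0$ and, with $\xi=ke\cdot x'(s)$,
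$$
b_+=\vartheta^{1/2}F,\qquad b_-=\vartheta^{1/2}J^{1/2}F\circ\beta .
$$
On these supports $\vartheta=k|e\cdot\nu|$, and $\xi$ stays at distance at least $c(\ln N)^{-2C}$ from $\pm k$. Hence $I_{b_\pm}\Lambda=I_{-i\vartheta b_\pm}+o(1)$ and $I_{b_\pm}\overline\Lambda=I_{i\vartheta b_\pm}+o(1)$. Since $u_1=\Lambda u_0-g=\overline\Lambda u_0-\widetilde g$, we obtain
$$
\|I_{b_+}g+I_{b_-}\widetilde g\|\le C\varepsilon^{-1}\|f\|+o(1)(\|g\|+\|u_0\|).
$$

It remains to show that $I_b^*I_b=\operatorname{Op}(|b|^2/\vartheta)+o(1)$ for $b=b_\pm$. The kernel of $I_b^*I_b$ is
$$
\frac1{2\pi\varepsilon}\int e^{ike\cdot(x(s)-x(s'))/\varepsilon}\,\overline{b(s,e)}\,b(s',e)\,de.
$$
By convexity, $|e^\perp\cdot(x(s)-x(s'))|\ge c(\ln N)^{-C}|s-s'|$ on the support of the integrand. Integration by parts shows that the kernel is $O(\varepsilon^\infty)$ for $|s-s'|\ge\varepsilon^{3/4}$.

For $|s-s'|\le\varepsilon^{3/4}$, replace $x(s)-x(s')$ by $x'(s)(s-s')$ and $b(s',e)$ by $b(s,e)$. By the Schur test, the error has norm $O(\varepsilon^{1/4})$. The substitution $\xi=ke\cdot x'(s)$, $|d\xi|=\vartheta\,de$, then gives the kernel of $\operatorname{Op}(|b|^2/\vartheta)$. ∎

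## 4. Asymptotics for random quasimodes of small influence

Every square integrable function of $(\omega_j)_{j\in\mathbb Z/N\mathbb Z}$ has the orthogonal Hoeffding expansion [27]
$$
v=\sum_Sv_S,\qquad v_S=\prod_{j\in S}(1-\mathbb E_j)\prod_{j\notin S}\mathbb E_j\,v,
$$
where $\mathbb E_j$ is the average over $\omega_j$. The *degree* of $v$ is the largest $|S|$ with $v_S\ne0$. If $v^{(j)}$ is obtained by replacing $\omega_j$ with an independent copy, then
$$
\sum_j\mathbb E\|v-v^{(j)}\|^2=2\sum_S|S|\,\mathbb E\|v_S\|^2. \tag{4.1}
$$

In this section functions take values in $\ell_2$, and all norms and scalar products include the expectation. The estimates of Section 3 extend to such functions by summing squares.

**Theorem 4.1.** *Suppose that, along a sequence $N\to\infty$, we are given $k_N\in K$ and random functions $\Psi$ with components in $D(H)$, such that*
$$
\|\Psi\|\le1,\qquad\|(H-k_N^2)\Psi\|=o(\varepsilon),\qquad\sum_S|S|\,\|\Psi_S\|^2\le C\ln^5N. \tag{4.2}
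$$
*Then $(A\Psi,\Psi)-\langle a\rangle_{k_N}\|\Psi\|^2\to0$.*

The proof needs several lemmas. We may assume $k_N\to k$ and take all limits along a free ultrafilter. Objects at finite $N$ are built from $k_N$, and limiting objects from $k$.

The first lemma concerns the classical dynamics. We let $Q$ act on measures on $\mathcal M$ with $s$ fixed. By $\check Q$ we denote its conjugate under $\xi\mapsto-\xi$.

**Lemma 4.1.** *Let $\mathsf m$ be a locally finite measure on $\mathcal M$ such that $\mathsf m\ge\beta_*(\mathsf mQ)$ or $\mathsf m\ge\beta_*^{-1}(\mathsf m\check Q)$. Then $\mathsf m$ is a constant multiple of $\mathsf l=ds\,d\xi$.*

**Proof.** Write either condition as $\mathsf m\ge L\mathsf m$. By Lemma 2.4, $L$ preserves mass and $L\mathsf l=\mathsf l$.

The map $\xi\mapsto s_{\pm1}(s,\xi)$ is a diffeomorphism onto $\mathbb T\setminus\{s\}$. So by Lemma 2.5, one step from any point gives a position with almost everywhere positive density. A second step gives such a density on $\mathcal M$. Thus $\mathsf l\ll\mathsf m$ whenever $\mathsf m\ge L\mathsf m$ and $\mathsf m\neq0$.

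For $c>0$, the finite measure $\mathsf m_c=\mathsf m\wedge c\mathsf l$ satisfies $L\mathsf m_c\le\mathsf m_c$, hence $L\mathsf m_c=\mathsf m_c$. The measures $\mathsf m-\mathsf m_c$ and $c\mathsf l-\mathsf m_c$ both satisfy the inequality and are mutually singular. One of them therefore vanishes. So for every $c$ we have $\mathsf m\le c\mathsf l$ or $\mathsf m\ge c\mathsf l$, which proves the lemma. ∎

**The limiting space.** Consider bounded sequences $(v_N)$ of random functions on $\mathbb T$ of degree $O(\ln^6N)$. Equip them with the scalar product $\lim(v_N,v_N')$, and let $\mathfrak H$ be the Hausdorff completion.

A local family raises the degree by $O(1)$, so all quasilocal families act on $\mathfrak H$. In particular, $\operatorname{Op}$ gives a representation of $C_0(\mathbb T\times\mathbb R)$. By the spectral theorem, bounded Borel functions of $(s,\xi)$ act on $\mathfrak H$. The spectral measure of a vector $v$ is denoted by $\mu_v$.

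Let $g,\widetilde g$ be the data of $\Psi$. They are bounded by (3.4). The function $\Psi'=\sum_{|S|>\ln^6N}\Psi_S$ has bounded trace, and $\mathcal N(\Psi')\to0$ by (4.2). The second inequality in (3.3) shows that its contribution to $g$ tends to zero. Thus $g$ and $\widetilde g$ define elements of $\mathfrak H$, and (3.2), (3.3) give
$$
\widetilde g=Tg,\qquad g=\mathbf 1_{|\xi|\le k}\,g,\qquad \mathbf 1_{|\xi|=k}\,\widetilde g=\mathbf 1_{|\xi|=k}\,g. \tag{4.3}
$$

Let $S_R=\{s:\operatorname{dist}(s,\varepsilon S)\le R\varepsilon\}$, and define projections $\Pi_R$ by $(\Pi_Rv)_S=\mathbf 1_{S_R}v_S$. On $\mathfrak H$ they increase to a projection $\Pi$ as $R\to\infty$. We call $v$ *fresh* if $\Pi v=0$. Note that $(1-\Pi_R)v$ at a point $s$ does not depend on the $\omega_j$ with $|\varepsilon j-s|\le R\varepsilon$.

A deterministic local family and its adjoint map the range of $\Pi_R$ into the range of some $\Pi_{R'}$. Therefore $\Pi$ commutes with deterministic quasilocal families, and with Borel functions of $(s,\xi)$.

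**Lemma 4.2.** *Let $v=\mathbf 1_{|\xi|\le k}\,v$ be fresh. Then $\mathbf 1_{|\xi|=k}Gv=0$ and $(1-\Pi)Tv=rv$. Moreover,*
$$
\mu_{Tv}(ds\,d\xi')=|r|^2\mu_v(ds\,d\xi')+4\vartheta(\xi')^2\Big(\int_\xi\sigma(\xi,\xi')\,\mu_v(ds\,d\xi)\Big)d\xi'. \tag{4.4}
$$
*Formula (4.4) also holds for $T^{-1}$, with $r(-\xi)$ and $\sigma(-\xi,-\xi')$ in place of $r$ and $\sigma$.*

**Proof.** Let $D$ be local and $R$ large. The block $\mathbf 1_iD\mathbf 1_j$ is independent of the pair $\mathbf 1_j(1-\Pi_R)v$, $\mathbf 1_i(1-\Pi_R)v'$. Hence $(Dv,v')=((\mathbb ED)v,v')$ for fresh $v,v'$. By approximation this holds for quasilocal $D$.

Let $m\in C_c(-k_*,k_*)$. Taking $D=mG$ and using Lemma 2.4 gives $(1-\Pi)mGv=m\ell v$. Since $G$ commutes on $\mathfrak H$ with continuous functions $\phi(s)$, we also have
$$
\int\phi\,m\,d\mu_{Gv}=(\mathbb E(G^*mG)\phi v,v).
$$
By (2.5), the restriction of $\mu_{Gv}$ to $|\xi'|<k_*$ is $|\ell|^2\mu_v+(\int\sigma\,\mu_v)\,d\xi'$. The second term is thus the measure of $\Pi Gv$. This gives $(1-\Pi)Tv=rv$ and (4.4).

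It also gives $\mathbf 1_{|\xi|=k}Gv=\ell\,\mathbf 1_{|\xi|=k}v$. The first assertion is to be read in this sense: it is claimed, and will be used, only for $v=\mathbf 1_{|\xi|<k}\,v$. The statement about $T^{-1}$ follows by complex conjugation. ∎

**The extended phase space.** We now record whether the billiard trajectory passes very close to the arcs indexed by $S$. Put
$$
\tau_S(s)=\frac1{2\ln N}\ln\Big(1+\sum_{j\in S}\frac1{\varepsilon^{1/5}+\sin^2\pi(s-\varepsilon j)}\Big).
$$
For $|S|=O(\ln^6N)$ and large $N$ we have $0\le\tau_S\le1$. The $m$-th derivative of each summand is at most $C_m\varepsilon^{-m/10}$ times that summand, so $|\partial^m\tau_S|\le C_m\varepsilon^{-m/10}$. Furthermore, for fixed $R$ and $\tau>0$ and large $N$,
$$
\tau_S>\tfrac1{20}\ \text{ on }S_R,\qquad \tau_S(s)\ge\tau\ \Longrightarrow\ \operatorname{dist}(s,\varepsilon S)\le C|S|^{1/2}\varepsilon^\tau. \tag{4.5}
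$$

Let $\widehat{\mathcal M}=\overline{\mathcal M}\times[0,1]^{\mathbb Z}$, with points $(z,(\tau_n))$, and let $\widehat\beta(z,(\tau_n))=(\beta z,(\tau_{n+1}))$. For a smooth function $F$ of finitely many coordinates put
$$
F_S(z)=F\big(z,(\tau_S(s_n(z)))_n\big).
$$
Then $F_S\circ\beta=(F\circ\widehat\beta)_S$.

Let $\varsigma_C=\chi_0(\vartheta\ln^CN)$, where $\chi_0$ is smooth, nondecreasing, zero on $[0,1]$ and one on $[2,\infty)$. Then $\varsigma_CF_S\in\Sigma$ uniformly in $S$. The rule $v_S\mapsto\operatorname{Op}(\varsigma_CF_S)v_S$ defines an operator on $\mathfrak H$ of norm at most $\sup|F|$.

On $\mathfrak H$ we have $\varsigma_C\varsigma_{C'}=\varsigma_C$ for $C'>C$. So the operators $\varsigma_C$ increase to a projection, and the operators just defined converge strongly as $C\to\infty$. Their limits $\mathcal P[F]$ form a representation of $C(\widehat{\mathcal M})$.

Let $\mathcal P(\cdot)$ be its projection-valued measure, and put $\widehat\mu_v=\|\mathcal P(\cdot)v\|^2$. On the range of $\mathcal P[1]$ this representation agrees with the action of functions of $(s,\xi)$, and $\mathcal P\{\vartheta>0\}=\mathbf 1_{|\xi|<k}$.

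Apply Lemma 3.3 to each $\Psi_S$ with the symbol $\varsigma_CF_S$, and sum the squares. By Lemma 3.2(1), $\varsigma_C\circ\beta-\varsigma_C\to0$ uniformly. Letting $C\to\infty$, we obtain
$$
\int F\,d\widehat\mu_g=\int J\cdot(F\circ\widehat\beta)\,d\widehat\mu_{\widetilde g}, \tag{4.6}
$$
first for squared moduli of smooth functions, and hence for all bounded Borel $F$.

The next lemma says that a wave leaving one of the arcs indexed by $S$ does not hit any of them again.

**Lemma 4.3.** *Let $\mathcal W=\{\tau_0>0,\ \tau_n=0\text{ for all }n\ne0\}$. Then $\Pi\,\mathcal P(\widehat{\mathcal M}\setminus\mathcal W)=0$.*

**Proof.** If $\phi$ is supported in $[0,1/20]$, then $\Pi_R\mathcal P[\phi(\tau_0)]=0$ by (4.5). Thus $\Pi\mathcal P\{\tau_0=0\}=0$.

For any symbol $b$, the Hilbert–Schmidt norm gives
$$
\|\mathbf 1_{S_R}\operatorname{Op}(b)\|^2\le2R|S|\,\sup_s\ \varepsilon\!\sum_{\xi\in2\pi\varepsilon\mathbb Z}|b(s,\xi)|^2. \tag{4.7}
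$$
Let $n\ne0$, let $\phi$ vanish on $[0,\tau]$, and take $b=\varsigma_C\,\phi(\tau_S\circ s_n)$. By (4.5) and Lemma 3.2(2), the right side is at most
$$
CR|S|^2\big(\varepsilon+(|S|^{1/2}\varepsilon^\tau)^c\big)\to0.
$$
Thus $\Pi\mathcal P\{\tau_n>0\}=0$. These sets, together with $\{\tau_0=0\}$, cover the complement of $\mathcal W$. ∎

**Lemma 4.4.** *The glancing part $\mathbf 1_{|\xi|=k}\,g$ is fresh.*

**Proof.** It equals $(1-\mathcal P[1])g+\mathcal P\{\vartheta=0\}g$. By (3.3), the vector $(1-\varsigma_C)g$ is represented by functions with frequencies in $\big||\xi|-k_N\big|\le\ln^{-C}N$. For $C\ge7$ it is fresh by (4.7). Letting $C\to\infty$ shows that the first term is fresh.

On $\{\vartheta=0\}$ we have $J=1$, $\beta=\mathrm{id}$ and, by (4.3), $\widehat\mu_g=\widehat\mu_{\widetilde g}$. So (4.6) says that the restriction of the finite measure $\widehat\mu_g$ to this set is invariant under the shift of $(\tau_n)$. The shifts of $\mathcal W$ are pairwise disjoint, so this restriction gives $\mathcal W$ measure zero. By Lemma 4.3 the second term is fresh. ∎

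For $j=0,1$ put
$$
\mathcal Z_j=\{\vartheta>0,\ \tau_n=0\text{ for all }n\ge j\},\qquad P_j=\mathcal P(\mathcal Z_j).
$$
Then $\widehat\beta^{-1}\mathcal Z_0=\mathcal Z_1$. We split the data as follows:
$$
g_+=P_0g,\qquad g_-=g-g_+,\qquad\widetilde g_+=P_1\widetilde g,\qquad\widetilde g_-=\widetilde g-\widetilde g_+.
$$

**Lemma 4.5.** *The vectors $g_+$ and $\widetilde g_-$ are fresh, and $\widetilde g_\pm=Tg_\pm$.*

**Proof.** The sets $\mathcal Z_0$ and $\{\vartheta>0\}\setminus\mathcal Z_1$ are disjoint from $\mathcal W$. So freshness follows from Lemmas 4.3 and 4.4.

By Lemma 4.2, $Tg_+=rg_++\Pi Tg_+$. The first term lies in the range of $P_0\le P_1$. By Lemma 4.3, the second lies in the range of $\mathcal P(\mathcal W\cap\{\vartheta>0\})\le P_1$. Hence $P_1Tg_+=Tg_+$ and
$$
\widetilde g_+=Tg_++d,\qquad d=P_1Tg_-.
$$
We prove $d=0$ by conservation of flux. The flux density $\vartheta^{-1}$ is singular, so we use $w=(\vartheta+\delta)^{-1}$ and let $\delta\to0$.

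First, the function
$$
J\cdot(w\circ\beta)-w=\frac{\delta(J-1)}{(J\vartheta+\delta)(\vartheta+\delta)}
$$
tends to zero boundedly, because $J-1=O(\vartheta)$. So (4.6) gives
$$
(w\widetilde g_+,\widetilde g_+)-(wg_+,g_+)\to0. \tag{4.8}
$$

Second, for $v=g_\pm$,
$$
(wTg_+,Tv)-(wg_+,v)=2i(w\vartheta Gg_+,v)-2i(w\vartheta g_+,Gv)+4(w\vartheta^2Gg_+,Gv).
$$
Here $w\vartheta\to\mathbf 1_{|\xi|<k}$ strongly. This indicator can be omitted in the limit, because $g_+=\mathbf 1_{|\xi|<k}\,g_+$, $v=\mathbf 1_{|\xi|\le k}\,v$ and $\mathbf 1_{|\xi|=k}Gg_+=0$. By (2.3) the limit is zero:
$$
(wTg_+,Tg_\pm)-(wg_+,g_\pm)\to0. \tag{4.9}
$$

Finally, $(wg_+,g_-)=0$ and
$$
(w\widetilde g_+,\widetilde g_+)=(wTg_+,Tg_+)+2\operatorname{Re}(wTg_+,Tg_-)+(wd,d).
$$
By (4.8) and (4.9), $(wd,d)\to0$. Since $w\ge(k+\delta)^{-1}$, we get $d=0$. ∎

**Proof of Theorem 4.1.** *The boundary measures.* Let $\mathsf m_\pm$ and $\widetilde{\mathsf m}_\pm$ be the restrictions to $\mathcal M$ of $\vartheta^{-1}\mu_{g_\pm}$ and $\vartheta^{-1}\mu_{\widetilde g_\pm}$. By (4.6), $\mathsf m_\pm=\beta_*\widetilde{\mathsf m}_\pm$. Applying (4.4) to $\widetilde g_+=Tg_+$ and to $g_-=T^{-1}\widetilde g_-$, we find
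$$
\mathsf m_+=\beta_*(\mathsf m_+Q),\qquad\widetilde{\mathsf m}_-=\beta_*^{-1}(\widetilde{\mathsf m}_-\check Q+\mathsf s),
$$
where
$$
\mathsf s=4\vartheta(\xi')\Big(\int_{|\xi|=k}\sigma(-\xi,-\xi')\,\mu_g(ds\,d\xi)\Big)d\xi'\ge0.
$$
By Lemma 4.1 both measures are multiples of $ds\,d\xi$. This forces $\mathsf s=0$, and then Lemma 2.5 with $\xi=\pm k$ gives $\mu_g\{|\xi|=k\}=0$. Thus, for some $c\ge0$,
$$
\mu_g=\mu_{\widetilde g}=c\,\vartheta\,ds\,d\xi. \tag{4.10}
$$

*The interior measure.* Let $\mu$ be the semiclassical measure of $\Psi$ in $\Omega$. By (4.2), it is carried by momenta of length $k$ and is invariant along chords. So it is the product of length along the chords and a measure $\mathsf n$ on their initial data in $\mathcal M$.

For $b\in C_c^\infty(\mathcal M)$ and small $y$, put
$$
\eta_0=(k^2\mathsf c-\xi^2)^{1/2},\qquad w_\pm=\operatorname{Op}(b)(-i\varepsilon\partial_y)\Psi\pm\operatorname{Op}(b\eta_0)\Psi.
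$$
Extend $\eta_0$ away from $\operatorname{supp}b$ as a smooth real symbol. Equation (3.1) gives $(-i\varepsilon\partial_y\mp\operatorname{Op}(\eta_0))w_\pm=O(\varepsilon)$ in $L_2(ds\,dy)$. Since $\operatorname{Op}(\eta_0)$ is symmetric up to $O(\varepsilon)$,
$$
\|w_\pm(y)\|=\|w_\pm(0)\|+O(y^{1/2}),\qquad w_+(0)=-i\operatorname{Op}(b)\widetilde g,\quad w_-(0)=-i\operatorname{Op}(b)g. \tag{4.11}
$$

On the energy shell, the symbol of the operator producing $w_+$ equals $2b\eta_0$ on departing rays and zero on arriving ones. The length element of a chord at the boundary is $(k/\vartheta)\,dy$. Average $\|w_+(y)\|^2$ smoothly over $\delta<y<2\delta$, and let $N\to\infty$ and then $\delta\to0$. We obtain $4k\vartheta\,\mathsf n=\mu_{\widetilde g}$. By (4.10), $\mathsf n$ is a multiple of $ds\,d\xi$, so $\mu$ is a multiple of the Liouville measure.

*No mass remains at the boundary.* We claim that $\lim_{\delta\to0}\lim_N\|\Psi\|_{L_2(y<\delta)}=0$. For frequencies separated from $\pm k$, this follows from (3.5) and from (4.11) applied to $w_+-w_-$.

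For the remaining frequencies use (3.6) with $v=\chi\Psi$, where $\chi$ equals one near $\pm k$ and is supported in a small neighbourhood of these points. Let $\phi(y)$ be nonincreasing, equal to one for $y\le\delta$ and to zero for $y\ge2\delta$. Integrating $(\phi E)'$ and using $\mathsf c_y\le-c$ gives
$$
c\|v\|^2_{L_2(y<\delta)}\le E(0)+\int\phi'E\,dy+C_\chi\delta+o(1).
$$
The integral has a nonpositive limit. Indeed, $\phi'\le0$, and on the energy shell the symbol of $E$ is $2\chi^2\eta^2$, where $\eta$ is dual to $y$.

Also $E(0)\le2\|\chi g\|^2+3\|\Lambda\chi\Psi|_{y=0}\|^2$. By (4.10) and (3.4), the limit of this expression tends to zero as $\operatorname{supp}\chi$ shrinks to $\{\pm k\}$. This proves the claim.

Since $\|\varepsilon\nabla\Psi\|$ is bounded, no mass escapes to infinite momenta either. Thus $\mu$ is the Liouville measure of total mass $\lim\|\Psi\|^2$. ∎

## 5. Asymptotics for all eigenfunctions

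We first estimate the influence of individual arcs on the resolvent. For $0<\rho\le1$ put
$$
\eta=\rho^{1/2}\varepsilon,\qquad\mathcal R=\eta(H-k^2-i\eta)^{-1},\qquad\|\mathcal R\|\le1.
$$

**Lemma 5.1.** *For each $j$, let $\mathcal R^{(j)}$ be obtained by an arbitrary change of $\omega_j$. Then*
$$
\sum_j\|(\mathcal R-\mathcal R^{(j)})f\|^2\le C\rho^{-1}\|f\|^2.
$$
*The same inequality holds for the adjoints.*

**Proof.** Let $u=\mathcal Rf$ and $L=\{y<4\varepsilon\}$. Since $\mathcal N(u)\le3\|f\|$, estimate (3.5) gives $\|u\|_{H^1_\varepsilon(L)}\le C\varepsilon^{1/2}\|f\|$. The same is true for $\mathcal R^*$ and for every configuration. By duality, $\|\mathcal R^{(j)}\mathbf 1_L\|\le C\varepsilon^{1/2}$.

Let $\chi_j=\chi(s/\varepsilon-j)\chi(y/\varepsilon)$, where $\chi\in C_c^\infty(-4,4)$ equals one on $[-3,3]$. Then $(1-\chi_j)u\in D(H^{(j)})$, and therefore
$$
u-\mathcal R^{(j)}f=\chi_ju+\mathcal R^{(j)}\big(\eta^{-1}[\varepsilon^2\Delta,\chi_j]u-\chi_jf\big).
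$$
The supports of the $\chi_j$ lie in $L$ and have bounded overlap. So the sum of the squared norms is at most
$$
C(1+\varepsilon\eta^{-2})\|u\|^2_{H^1_\varepsilon(L)}+C\varepsilon\|f\|^2\le C\rho^{-1}\|f\|^2.
$$
The sign of $\eta$ played no role. ∎

**Proof of Theorems 1.1 and 1.2.** Suppose Theorem 1.2 is false. Then its conclusion fails with probability greater than $\varepsilon^M$ along a sequence with $N\to\infty$ and $\rho=\rho_N\to0$. Since $N$ can be taken arbitrarily large for each $\rho$, we may assume $\rho\ge1/\ln N$.

Choose a $\rho\varepsilon$-net in $\{k^2:k\in K\}$ with $O(N^2)$ points. We find deterministic $k_N\in K$ and a sign such that, with probability at least $\varepsilon^{M+3}$, some normalized $\psi$ satisfies
$$
\|(H-k_N^2)\psi\|\le2\rho\varepsilon,\qquad\pm\big((A\psi,\psi)-\langle a\rangle_{k_N}\big)>\delta/2.
$$
Passing to a subsequence, and changing the sign of $a$ if necessary, we may assume that $k_N\to k$ and that the sign is $+$.

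Fix $C_0\ge\sup_N\|A\|+\sup|a|$. Put $B=(C_0+A)/2C_0$ and $\varkappa=(C_0+\langle a\rangle_k)/2C_0$, so that $0\le B\le1$ and $\varkappa\ge0$. With $\mathcal R$ built from $k_N$, let
$$
X=\mathcal R^*B\mathcal R,\qquad0\le X\le1.
$$
For the functions $\psi$ above, $\mathcal R\psi=i\psi+O(\rho^{1/2})$. Hence, for some fixed $\delta'>0$,
$$
\mathbb P\{\|X\|\ge\varkappa+3\delta'\}\ge\varepsilon^{M+3}.
$$
Comparison with the Neumann eigenvalues gives $\operatorname{tr}X\le\operatorname{tr}\mathcal R^*\mathcal R\le CN^2$.

Let $q=\lceil\ln^2N\rceil$ and $\mathsf t_m=\mathbb E\operatorname{tr}X^m$. Then $\mathsf t_{2q}\ge\varepsilon^{M+3}(\varkappa+3\delta')^{2q}$. For $m\ge2q-2$, the eigenvalues below $\varkappa+2\delta'$ contribute at most $CN^2(\varkappa+2\delta')^{m-1}=o(\mathsf t_{2q})$ to $\mathsf t_m$. Therefore, for large $N$,
$$
\mathsf t_{2q+1}\ge(\varkappa+\delta')\,\mathsf t_{2q},\qquad\mathsf t_{2q-2}\le C\,\mathsf t_{2q}. \tag{5.1}
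$$

Define
$$
\Psi=\mathsf t_{2q}^{-1/2}\,\mathcal RX^q .
$$
Applying this Hilbert–Schmidt operator to a fixed orthonormal basis, we regard it as a random $\ell_2$-valued function. With the norms of Section 4,
$$
\|\Psi\|\le1,\qquad\|(H-k_N^2)\Psi\|\le2\eta=o(\varepsilon),\qquad(B\Psi,\Psi)=\frac{\mathsf t_{2q+1}}{\mathsf t_{2q}}\ge\varkappa+\delta'. \tag{5.2}
$$

Let us check the last condition in (4.2). For nonnegative compact operators $X,Y$, expansion in their eigenbases and the inequality $|x^q-y^q|\le q|x-y|\max(x,y)^{q-1}$ give
$$
\|X^q-Y^q\|_{HS}^2\le q^2\big(\|(X-Y)X^{q-1}\|_{HS}^2+\|(X-Y)Y^{q-1}\|_{HS}^2\big).
$$
Take $Y=X^{(j)}$. The two terms on the right then have equal expectations. Since
$$
X-X^{(j)}=(\mathcal R-\mathcal R^{(j)})^*B\mathcal R+\mathcal R^{(j)*}B(\mathcal R-\mathcal R^{(j)}),
$$
the inequality of Lemma 5.1 holds for $X$ as well. Consequently,
$$
\sum_j\mathbb E\|X^q-(X^{(j)})^q\|_{HS}^2\le Cq^2\rho^{-1}\mathsf t_{2q-2}.
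$$
Lemma 5.1 also gives $\sum_j\mathbb E\|(\mathcal R-\mathcal R^{(j)})X^q\|_{HS}^2\le C\rho^{-1}\mathsf t_{2q}$. By (4.1) and (5.1),
$$
\sum_S|S|\,\|\Psi_S\|^2\le Cq^2\rho^{-1}\le C\ln^5N.
$$

Theorem 4.1 now yields $(B\Psi,\Psi)=\varkappa\|\Psi\|^2+o(1)\le\varkappa+o(1)$, which contradicts (5.2). This proves Theorem 1.2, and with it Theorem 1.1. ∎

**Proof of Theorem 1.3.** We work on the event of Theorem 1.2. Let $A'$ be the compression of $A-\langle a\rangle_{\sqrt H}$ to the spectral subspace in question. For large $N$, its further compression to any spectral interval of $H$ of length $\rho\varepsilon$ has norm at most $2\delta$.

Take $\phi\ge0$ with $\int\phi=1$ and $\operatorname{supp}\widehat\phi\subset[-\rho/2,\rho/2]$. Partition the spectrum into intervals of length $\rho\varepsilon/2$. The operator
$$
\int\phi(t)\,e^{itH/\varepsilon}A'e^{-itH/\varepsilon}\,dt
$$
is block tridiagonal with respect to this partition, with blocks of norm at most $2\delta$. Its norm is therefore at most $6\delta$.

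The function $t_1^{-1}\mathbf 1_{[0,t_1]}$ differs from its convolution with $\phi$ by $o(1)$ in $L_1$ as $t_1\to\infty$. So for $t_1\ge t_0$, with $t_0$ independent of $N$, the time average of $A'$ has norm at most $7\delta$. It remains to replace $\delta$ by $\delta/7$. ∎

## 6. Appendix

Here we prove Lemma 2.5. Fix $k<k_*$ and $\xi\in[-k,k]$.

We first choose a 1-periodic set $\gamma_*$ and a local modification $\gamma_*'$ of it. Under (C1), take two different points in the support of the law of $\omega_0$. Let $\gamma_*$ use the first point in every cell, and let $\gamma_*'$ use the second point in the cell $j=0$ instead. Under (C2), take $\gamma_*=\mathbb R$ and $\gamma_*'=\mathbb R\setminus(1/4,3/4)$. Put $W_*=U_{\gamma_*',\xi}-U_{\gamma_*,\xi}$.

*Step 1: if $\sigma(\xi,\xi')=0$, then $\widehat W_*(\xi')=0$.*

Consider the Hoeffding components $U_S$ of $U_{\gamma(\omega),\xi}$, for finite nonempty $S\subset\mathbb Z$. They take values in $H_+^{1/2}$ by Lemma 2.2. The sum $\widehat{\Delta_0}(\xi')=\sum_{\max S=0}\widehat U_S(\xi')$ is orthogonal, so all its terms vanish. By translation, $\widehat U_S(\xi')=0$ for every $S\ne\emptyset$. Hence the Fourier transform of $U^{(0)}-U$ vanishes at $\xi'$ almost surely.

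With positive probability, the pair $(\gamma(\omega),\gamma(\omega^{(0)}))$ is arbitrarily close to $(\gamma_*,\gamma_*')$ on any given bounded interval. We can thus choose pairs that have this vanishing property and converge to $(\gamma_*,\gamma_*')$. By Lemma 2.2, the corresponding differences converge to $W_*$ weakly in $H^{1/2}_+$. This proves the claim.

*Step 2: if $\widehat W_*$ vanishes on a set of positive measure, then $W_*=0$.*

Under (C2) the function $W_*$ has compact support, and the claim is clear. Under (C1), formula (2.2) and the symmetry of $G_{\gamma_*}$ give
$$
\widehat W_*(-\zeta)=\int\big(\chi W_*\,e_\zeta+\chi\Lambda W_*\cdot U_{\gamma_*,\zeta}-\chi W_*\cdot\Lambda U_{\gamma_*,\zeta}\big)\,dt .
$$
The factors $\chi W_*$ and $\chi\Lambda W_*$ have compact support. The function $e_{-\zeta}U_{\gamma_*,\zeta}$ is 1-periodic and solves the cell version of (2.1), with symbol $\Lambda(\zeta+2\pi l)$, $l\in\mathbb Z$. By Lemma 2.1, this cell problem is invertible for every real $\zeta$.

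The cell operator is analytic in $\zeta$ outside $\pm k+2\pi\mathbb Z$. Since $0<2k<2\pi$, at each of these exceptional points exactly one of the functions $\Lambda(\zeta+2\pi l)$ has a branch point. That function extends holomorphically to an adjacent upper or lower half-disc, continuously up to the diameter. The inverse of the cell operator, and hence $\widehat W_*$, inherit these properties.

If $\widehat W_*$ vanishes on a set of positive measure, it vanishes on a whole interval between two exceptional points. The boundary uniqueness theorem carries the vanishing across every exceptional point. So $W_*=0$.

*Step 3: $W_*\ne0$.*

Otherwise $U=U_{\gamma_*,\xi}$ solves (2.1) for both sets. Their symmetric difference contains an interval, on which $U=0$ and $\Lambda U=e_\xi$. Consider
$$
u=e^{-y\Lambda}U+e_\xi\,\frac{\sin(\vartheta(\xi)y)}{\vartheta(\xi)},
$$
where the fraction is read as $y$ if $|\xi|=k$. This function solves $(\partial_t^2+\partial_y^2+k^2)u=0$ for $y>0$. Its Cauchy data $U$ and $e_\xi-\Lambda U$ vanish on an interval, so $u=0$ by unique continuation. Then $U=0$ and $e_\xi=\Lambda U=0$, which is impossible.

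The three steps prove Lemma 2.5. ∎
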